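\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fK}{\mathfrak{K}}

\begin{document}
\title{Products of elliptic curves over totally real fields are modular}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that each cohomology group of a product of elliptic curves over a totally real field is automorphic. More generally, the automorphic representation of such a curve has a tensor product with every automorphic representation of $\GL_n$, for every $n$.
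\end{abstract}
\maketitle

\section{Introduction}

Elliptic curves over $\Q$ are modular by the work of Wiles, Taylor--Wiles and Breuil--Conrad--Diamond--Taylor \cite{wiles,tw,bcdt}. Most later work has enlarged the base field. In this article we also enlarge the class of varieties: we treat all products of elliptic curves over all totally real fields.

We call a smooth projective variety $Y$ over a number field $F$ \emph{modular} if for every $i$ there is an isobaric automorphic representation of $\GL_{b_i}(\A_F)$ whose Satake parameters agree with the Frobenius eigenvalues on $H^i(Y_{\overline F},\Q_\ell)$ at almost all places. Here $b_i$ is the $i$-th Betti number. For an elliptic curve $E$ over a totally real field we ask, as usual, that the representation for $i=1$ come from a Hilbert newform of parallel weight 2. We write $\pi_E$ for its unitary twist.

Modularity of elliptic curves was proved over real quadratic fields by Freitas, Le Hung and Siksek \cite{fls}, over totally real cubic fields by Derickx, Najman and Siksek \cite{dns}, and over totally real quartic fields without $\sqrt5$ by Box \cite{box}. Very recently Le Hung has treated arbitrary totally real fields, as reported in \cite[Remark 1.1]{mpv}. Imaginary quadratic fields are settled in \cite{openai}, which builds on Caraiani--Newton \cite{cn}.

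Much less is known about products, whose cohomology contains the tensor products of the groups $H^1$. Two modular factors are covered by Ramakrishnan \cite{ram}, and powers of a single modular curve by Newton and Thorne \cite{nt}. For three factors the $L$-functions were continued by Garrett and by Piatetski-Shapiro and Rallis \cite{garrett,psr}. To our knowledge, automorphy for three general curves and meromorphic continuation for four have not been established, even over $\Q$.

\begin{theorem}\label{main}
Let $E_1,\ldots,E_r$ be elliptic curves over a totally real number field. Then $E_1\times\cdots\times E_r$ is modular.
\end{theorem}

In particular, the $L$-function of each cohomology group is meromorphic on $\mathbb C$, and has a functional equation after finitely many Euler factors are modified. The case $r=1$ contains the theorem of Box. By the K\"unneth formula and induction on $r$, Theorem \ref{main} is a consequence of the following.

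\begin{theorem}\label{tensor}
Let $E$ be an elliptic curve over a totally real field $F$, and let $\sigma$ be any isobaric automorphic representation of $\GL_n(\A_F)$. Then $E$ is modular, and there is an isobaric automorphic representation $\pi_E\boxtimes\sigma$ of $\GL_{2n}(\A_F)$ with the following property. At each finite place where $\pi_E$ and $\sigma$ are unramified, it is unramified and its Satake parameter is the tensor product of theirs.
\end{theorem}

For $n=2$ and $n=3$ the tensor product is due to Ramakrishnan \cite{ram} and Kim--Shahidi \cite{ks}. For larger $n$, automorphy lifting gives cases in which $\sigma$ is self-dual and the product is regular algebraic; see \cite{adp}. In Theorem \ref{tensor}, $\sigma$ need not be self-dual or algebraic.

Our strategy is to use the modularity of $E$ over \emph{all} totally real extensions of $F$ of degree at most $d$. Each extension gives a Voronoi summation formula. We assemble these into a summation formula on a space of pairs of matrices and vectors. An induction on $d$ turns it into an identity between Kuznetsov formulas for $\GL_d\times\GL_d$. This yields functional equations for $L(s,\pi_E\times\tau\times\tau')$, where $\tau$ and $\tau'$ have rank $d$ and $\tau$ is spherical at infinity. We then prove a converse theorem which tolerates that restriction.

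Several ideas are borrowed. The space of orbits is a variant of that of Jacquet and Rallis \cite{jr}, where partial Fourier transforms were exploited by Zhang \cite{zhang} and Beuzart-Plessis \cite{bp}. With an Eisenstein series in place of $\pi_E$, our identity would be a trace formula in the style of Jacquet--Zagier \cite{jz}. Replacing an inducing character by the Satake parameters of a cusp form is an idea of Ikeda \cite{ikeda}. The first half of the proof of our converse theorem follows Cogdell and Piatetski-Shapiro \cite{cps}.

\subsection{Automorphic representations}\label{notation}
Write $\A=\A_F$ and fix a non-trivial character $\psi$ of $\A/F$. The letter $k$ denotes a completion of $F$. In $G=\GL_d$, let $T$ be the diagonal torus and $N$ the upper unipotent group, with character $\psi(n)=\psi(\sum n_{i,i+1})$. Put $\ee=(0,\ldots,0,1)$, and write $g^{-t}$ for the inverse transpose. Additive measures are self-dual, and other Haar measures give the integral points volume 1 at almost all places. We write $\|\cdot\|$ for local or adelic heights and $\cS$ for Schwartz spaces. For $k=\R$ the latter are taken in the sense of \cite{ag}, and distributions are tempered.

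We use the Rankin--Selberg theory of \cite{jpss,jacquet}, for irreducible generic representations and for standard modules. Let $W,W'$ be Whittaker functions of $\rho,\rho'$ for opposite characters, and let $\Phi\in\cS(k^d)$. The integral
\[
Z(s,W,W',\Phi)=\int_{N\backslash G}W(g)W'(g)\Phi(\ee g)|\det g|^s\,dg
\]
is an entire multiple of $L(s,\rho\times\rho')$, bounded at infinity in vertical strips. At a finite place the $L$-factor is a finite sum of such integrals. With $\widetilde W(g)=W(w_0g^{-t})$, where $w_0$ is the long Weyl element, one has
\begin{equation}\label{lfe}
Z(1-s,\widetilde W,\widetilde W',\widehat\Phi)=\omega_{\rho'}(-1)^{d-1}\gamma(s,\rho\times\rho',\psi)Z(s,W,W',\Phi).
\end{equation}
A partial $L$-function $L^S(s)$, with dual $\widetilde L^S(s)$, is called \emph{nice} if it is entire of finite order and
\begin{equation}\label{gfe}
L^S(s)=\prod_{v\in S}\gamma_v(s)\prod_{v\notin S}\epsilon_v(s)\cdot\widetilde L^S(1-s).
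\end{equation}
This holds for a pair of cuspidal representations, provided no twist of one by a power of $|\det|$ is dual to the other \cite{shahidi}. Finally, an isobaric representation is determined by almost all of its Satake parameters \cite{js}.

\subsection{Consequences of modularity lifting theorems}
We claim no novelty for the next theorem. Since everything rests on it, we show how it follows from the prime switch of \cite{openai}.

\begin{theorem}\label{lehung}
Every elliptic curve $E$ over a totally real field $F$ is modular.
\end{theorem}

\begin{proof}
We use two results over a totally real field $F'$.
\begin{itemize}
\item[(a)] An elliptic curve whose mod 5 representation is absolutely irreducible over $F'(\zeta_5)$ is modular \cite[Theorem 3]{fls}.
\item[(b)] Let $\ell\neq2,5$. Consider a finitely ramified two-dimensional $\ell$-adic representation with cyclotomic determinant, potentially semistable with Hodge--Tate weights $0,1$. If its reduction is modular and absolutely irreducible over $F'(\zeta_\ell)$, then it is modular \cite[Th\'eor\`eme 3.2.2]{bd}.
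\end{itemize}
We may assume that $E$ has no CM. By Serre's open image theorem there is a prime $p>5$ for which the Galois image on $E[p]$ contains $\mathrm{SL}_2(\mathbb F_p)$. Put $m=3p$.

In \cite[Sections 3 and 4]{openai}, which work over any number field, a family of $\mu_m$-covers $C_t\to B_t$ is constructed over an open subset of the affine line. It has these properties. The curve $B_t$ is a quadratic twist of $E$. Its involution $-1$ lifts to an involution $j$ of $C_t$ which inverts $\mu_m$. The module $H_1(C_t,\Z)$ is free of rank two over $\Z[\mu_m]$. In a suitable basis, the geometric monodromy contains an upper and a lower unipotent matrix with off-diagonal entries $\pm(2-z-z^{-1})$, where $z$ generates $\mu_m$.

Let $F'=F(\zeta_m+\zeta_m^{-1})$. Twist the Jacobian of $C_t$ by the automorphism $-j$ along $F'(\zeta_m)/F'$. On the twist, both $z$ and $j$ are defined over $F'$. Each character $\theta$ of $\mu_m$ thus cuts out a compatible system $V_\theta$ of rank two. The alternating form $\langle x,jy\rangle$ shows that its determinant is cyclotomic, so its Hodge--Tate weights are $0,1$. If $\eta,\kappa$ have orders $3,p$, then freeness gives
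\[
V_\eta\equiv V_{\eta\kappa}\pmod p,\qquad V_{\eta\kappa}\equiv V_\kappa\pmod 3,\qquad V_\kappa\equiv V_1\pmod p.
\]
Here $V_1$ comes from $B_t$. Also $V_\eta$ comes from an elliptic curve, because $z$ and $j$ generate $M_2(\Q)$ on the corresponding abelian surface.

The geometric monodromy is absolutely irreducible on $V_\eta$ modulo $5$ and $p$, and on $V_\kappa$ modulo $3$. By Hilbert irreducibility there is $t\in F'$ for which these three representations are absolutely irreducible over $F'(\zeta_{15p})$. Then $V_\eta$ is modular by (a), and three applications of (b) show that $V_1$ is modular. We conclude by twisting and solvable descent.
\end{proof}

We next reduce Theorem \ref{tensor} to a special case.

\begin{theorem}\label{semistable}
Suppose that $E$ has good or split multiplicative reduction at every finite place, and that $\sigma$ is unitary and cuspidal. Let $u$ be a finite place where $\pi_E$ and $\sigma$ are unramified. Then the conclusion of Theorem \ref{tensor} holds, except possibly at $u$.
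\end{theorem}

\begin{proof}[Proof of Theorem \ref{tensor}, assuming Theorem \ref{semistable}]
Comparing two choices of $u$ removes the exception, and isobaric sums remove the hypothesis on $\sigma$. For general $E$, let $m_v$ be the least degree of a Galois extension of $F_v$ over which the reduction is good or split multiplicative. We use induction on $\prod m_v$, over all $F$ simultaneously.

Suppose $m_{v_0}>1$. A minimal extension at $v_0$ has a cyclic subextension of some prime degree $\ell$. Consider all totally real cyclic extensions $K/F$ of degree $\ell$ which induce it at $v_0$, and in which no place with $m_v>1$ splits. By induction, the tensor product $\Pi_K$ of the base changes exists over each $K$. Any two of these agree over the compositum.

Ramakrishnan's descent criterion \cite[Appendix 1]{kim} states that an infinite family of isobaric representations over cyclic extensions of one prime degree, agreeing over composita, consists with finitely many exceptions of the base changes of a single isobaric $\Pi$. Let $v$ be a place where $\pi_E$ and $\sigma$ are unramified. By Grunwald--Wang it splits in infinitely many of the fields $K$. Hence $\Pi_v$ is as required.
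\end{proof}

\subsection{Overview}
Section \ref{methods} contains the converse theorem and some local tools. We prove the summation formula in Section \ref{Xsec}. In Section \ref{Lsec} we expand it spectrally and deduce Theorem \ref{semistable}.

\section{Methods for proving automorphy}\label{methods}

\subsection{A converse theorem}
We call a representation of $\GL_d(\R)$ \emph{spherical} if it has a non-zero $\mathrm O(d)$-fixed vector.

\begin{theorem}\label{converse}
Let $F$ be totally real, let $d\geq2$, and let $S$ be a finite set of places containing the real places and a finite place $u$. For each $v$ let $\Pi_v$ be a standard module of $G(F_v)$. Assume that $\Pi_v$ is unramified for $v\notin S$, and that its Satake parameters and their inverses are bounded by a fixed power of the norm of $v$.

Suppose that $L^S(s,\Pi\times\tau)$ is nice for every unitary cuspidal representation $\tau$ of $G(\A)$ which is supercuspidal at $u$ and spherical at the real places. Then there is an isobaric automorphic representation, unramified outside $S$, with the same Satake parameters as $\Pi$ at all $v\notin S$.
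\end{theorem}

\begin{proof}
\emph{Step 1: local data.} For $v\in S$ we choose a tensor $\sum W_i\otimes\Phi_i$, with $W_i$ in the Whittaker model of $\Pi_v$ and $\Phi_i\in\cS(F_v^d)$. Put
\[
\cW_v(g)=\sum W_i(g)\Phi_i(\ee g),\qquad \widetilde\cW_v(g)=\sum\widetilde W_i(g)\widehat\Phi_i(\ee g).
\]
At finite $v$, the Kirillov model lets us make $\cW_v$ any smooth $(N,\psi)$-equivariant function with compact support modulo $N$. We take a non-zero one. At $u$ we also take the tensor in a supercuspidal Bernstein component.

Fix a large constant $C$. At real $v$, let $p$ be a non-zero polynomial cancelling the poles of $L(s,\Pi_v)$ in $\mathrm{Re}\,s>-C-1$. Start with an $\mathrm O(d)$-fixed tensor. Apply the element of the centre of the enveloping algebra which multiplies the zeta integral against $\boxplus_i|\cdot|^{\mu_i}$ by $\prod_ip(s+\mu_i)$. The resulting zeta integrals against unitary generic representations are holomorphic for $\mathrm{Re}\,s>-C$. We can arrange $\cW_v\neq0$, because some zeta integral against a spherical vector is non-zero.

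\emph{Step 2: a Poisson formula.} Let $W^S$ be the spherical Whittaker function of $\Pi^S$, and let $\Phi\in\cS((\A^S)^d)$. Put $\cW(g)=\cW_S(g_S)W^S(g^S)\Phi(\ee g^S)$ and define $\widetilde\cW$ likewise. By the usual gauge estimates \cite[Section 6]{cps}, the series
\[
\theta(g)=\sum_{\gamma\in N(F)\backslash G(F)}\cW(\gamma g),\qquad
\widetilde\theta(g)=|\det g|^{-1}\sum_{\gamma\in N(F)\backslash G(F)}\widetilde\cW(\gamma g^{-t})
\]
converge and have uniform moderate growth. They are cuspidal by the choice at $u$. They can pair non-trivially only with cusp forms in the representations $\tau$ of the statement.

Integrate them against such a cusp form times $|\det|^s$, with $\mathrm{Re}\,s\gg0$ for $\theta$ and $\mathrm{Re}\,s\ll0$ for $\widetilde\theta$. The ranges of convergence can be taken independent of $\tau$. The integrals unfold to products of local zeta integrals, and these agree by \eqref{lfe} and \eqref{gfe}. The common function is holomorphic for $\mathrm{Re}\,s>-C$ by Step 1, so it is entire if $C$ is large. It is bounded in vertical strips by Phragm\'en--Lindel\"of. Mellin inversion gives $\theta=\widetilde\theta$.

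For $x\in F^d$ put $\mu_g(x)=\sum_{\ee\gamma=x}\cW_S(\gamma g_S)W^S(\gamma g^S)$. Grouping the terms of $\theta=\widetilde\theta$ by $\ee\gamma$, and translating $\Phi$ by $g^S$, we obtain
\begin{equation}\label{poisson}
\sum_{x\in F^d}\mu_g(x)\Phi(x)=\sum_{\xi\in F^d}\nu_g(\xi)\widehat\Phi(\xi)\qquad\text{for all }\Phi\in\cS((\A^S)^d).
\end{equation}
Here $\nu_g$ is formed in the same way from $\widetilde\theta$.

Both $\mu_g$ and $\nu_g$ have bounded support at the finite places of $S$. Let $h(x)$ be the least positive integer making $x$ integral, and let $|x|$ be the archimedean norm. Whittaker series over the mirabolic subgroup have moderate growth, and the $\Phi_i$ are Schwartz. So there is an $A$ such that
\[
|\mu_g(x)|+|\nu_g(x)|\ll_B h(x)^A(1+|x|)^{-B}\qquad\text{for all }B.
\]
Here and below, implied constants are polynomial in $\|g_\infty\|$ when the finite part of $g$ stays in a compact set.

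\emph{Step 3: continuity.} Let $x_1,x_2\in F^d$ lie in a fixed compact subset of $F_S^d$ and have a common denominator at most $H$. Suppose they are so close at each finite $v\in S$ that $\psi_v((x_1-x_2)\cdot\xi)=1$ on the support of $\nu_g$. We claim that
\begin{equation}\label{holder}
|\mu_g(x_1)-\mu_g(x_2)|\ll H^{1/2}|x_1-x_2|+H^{-1}.
\end{equation}
Let $M$ be a positive integer prime to $S$, and let $\Phi_0$ be the characteristic function of $M\prod_{v\notin S}\cO_v^d$. Apply \eqref{poisson} to $\Phi_0(\cdot-x_i)$. The left side is $\mu_g(x_i)+O_B(H^AM^{-B})$, since the other terms differ from $x_i$ by non-zero elements of $M$ times a fixed lattice. As $\psi$ is trivial on $F$, the right side is
\[
\sum_\xi\nu_g(\xi)\widehat\Phi_0(\xi)\psi_S(x_i\cdot\xi)^{-1}.
\]
Only $\xi$ with $h(\xi)\ll M$ contribute. So the two right sides differ by $O(M^{A'}|x_1-x_2|)$ for a fixed $A'$. Taking $M\asymp H^{1/(2A')}$ and $B$ large proves \eqref{holder}. The constant is polynomial in the archimedean size of the compact set.

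Fix a rational prime $\ell$ prime to $S$. Given $y\in F_S^d$, choose $x_j\in F^d$ such that $\ell^jx_j$ has bounded denominator, $|x_j-y|\ll\ell^{-j}$, and $x_j$ lies in a fixed small neighbourhood of $y$ at the finite places of $S$. By \eqref{holder}, consecutive values $\mu_g(x_j)$ differ by $O(\ell^{-j/2})$. They therefore have a limit $\mu_g^*(y)$. By \eqref{holder} again, it is independent of the sequence, and equals $\mu_g(y)$ if $y\in F^d$.

Since $\cW_SW^S$ is a Whittaker coefficient of $g\mapsto\mu_g(\ee)$, there is a $g_0$ with $\mu_{g_0}(\ee)\neq0$. Put $y_0=\ee g_{0,S}$ and
\[
\varphi(g)=\mu_g^*(y_0g_S^{-1}).
\]
We have $\mu_{\gamma g}(x)=\mu_g(x\gamma)$ for $\gamma\in G(F)$, so $\varphi$ is left $G(F)$-invariant. It is non-zero, continuous, of moderate growth, and fixed by a compact open subgroup. It is unramified outside $S$ and has the Hecke eigenvalues of $W^S$.

\emph{Step 4: the representation.} We may make $\varphi$ smooth by convolution. Choose a standard parabolic subgroup, with Levi $L$, which is minimal among those along which the constant term is non-zero. After translating $\varphi$ at $S$, this term restricts to a non-zero cuspidal function on $L(\A)$. Pair it over $L(F)\backslash L(\A)^1$ with a suitable vector, unramified outside $S$, of a cuspidal representation $\rho$. We get a non-zero continuous function $c$ on $L(\A)/L(\A)^1\simeq\R^r$.

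For $v\notin S$, the spherical Hecke algebra of $L$ acts on $c$ by linear combinations of translations. This algebra is finite over that of $G$, so $c$ generates a finite-dimensional module. Take two places of different residue characteristics. The central uniformisers of the blocks of $L$ at these places give translations which generate a dense subgroup of $\R^r$. A joint eigenvector for them in the module generated by $c$ is therefore a character. It satisfies the same Hecke equations as $c$. Twisting $\rho$ by this character and inducing gives the required isobaric representation.
\end{proof}

\subsection{Bessel distributions}
Let $\tau$ be an irreducible generic representation of $G(k)$. Let $\lambda$ be a Whittaker functional on $\tau$ for $N$, and let $\lambda^-$ be one on the contragredient for $N^t$; the generic characters may be arbitrary. The \emph{Bessel distribution} is $B_\tau(f)=\lambda(\tau(f)\lambda^-)$. For $k=\R$, let $T_+$ be the group of positive diagonal matrices.

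\begin{lemma}\label{bessel}
The distribution $B_\tau$ is non-zero on the open cell $NTN^t$. If $k=\R$ and $\tau$ is spherical, it is non-zero on $NT_+N^t$.
\end{lemma}

\begin{proof}
Suppose first that $k$ is non-archimedean, with uniformiser $\varpi$. After a translation, we may work with functionals for $(N,\psi^{\pm1})$, with $\psi$ unramified, and with the cell $NTw_0N$. Let $Y$ be the lower triangular nilpotent Jordan block. On $K_r=1+\varpi^rM_d(\cO)$, consider the character $\theta(\kappa)=\psi(\varpi^{-2r}\mathrm{tr}\,Y(\kappa-1))$.

For large $r$, the theory of Howe vectors \cite{baruch} gives $t\in T$ with the following property. The eigenspace of $tK_rt^{-1}$ in $\tau$ for the conjugate of $\theta$ is a line on which the Whittaker functional is non-zero. The same holds dually for the contragredient.

Choose $c\neq0$ so that $g=\exp(cY)$ is integral. This element lies in the open cell, as one sees from the principal $\mathrm{SL}_2$. It normalises $(K_r,\theta)$. So the function defined by $\theta^{-1}$ on $tgK_rt^{-1}$ acts as a non-zero multiple of the projector onto the line, and $B_\tau$ is non-zero on it. For large $r$ its support lies in the open cell.

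For $k=\R$ the first assertion is due to Shalika \cite[Section 2]{shalika}: a Casimir eigendistribution which is equivariant on both sides under generic characters, and vanishes on the open cell, is zero.

Now let $\tau$ be spherical. For smooth $\mathbf v$, the function $\lambda(\tau(t)\mathbf v)$ on $T_+$ has an asymptotic expansion as the simple roots tend to $0$, with coefficients continuous in $\mathbf v$ \cite[Section 15.2]{wallach}. For the spherical vector the expansion converges, so it is non-zero. A minimal exponent and the top power of the logarithms give a non-zero $N$-invariant $T_+$-eigenfunctional $\beta$ on $\tau$. By construction, $\beta(\mathbf v)=0$ whenever $\lambda(\tau(t)\mathbf v)$ vanishes on $T_+$.

Since $\tau$ is spherical, Frobenius reciprocity shows that $\beta$ is evaluation at $1$ for an embedding of $\tau$ in a spherical principal series induced from $TN$. Since $\tau$ is also generic, it is the whole principal series. In this model $\lambda^-$ is a Jacquet integral, so on $TNN^t$ it is a smooth nowhere vanishing function. If $f\geq0$ is non-zero and concentrated near $1$, then $\beta(\tau(f)\lambda^-)\neq0$. Hence $B_\tau$ is non-zero on some left $T_+$-translate of $f$.
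\end{proof}

\subsection{Voronoi summation}
From now on $E$ is as in Theorem \ref{semistable}, and $\pi=\pi_E$. We call a place \emph{good}, \emph{multiplicative} or \emph{real} in the evident sense. At a good place, $\pi_v$ is induced from $(\chi_v,\chi_v^{-1})$ for some unitary unramified $\chi_v$, which we fix. At the other places we put $\chi_v=|\cdot|^{1/2}$. Then $\pi_v$ is the irreducible subrepresentation of the induced representation, and the quotient is trivial. Note that $\chi_v(-1)=1$, and that $\chi=\prod\chi_v$ is \emph{not} assumed trivial on $F^\times$.

Let $K$ be an \'etale algebra over $k$, and let $\pi_K$ be the local base change. For $\Phi\in\cS(K\times K)$ and $e\in K^\times$ put
\begin{align*}
W_\Phi(e)&=|\Nm\,e|^{1/2}\int_{K^\times}\Phi(et,t^{-1})\chi(\Nm(et^2))\,d^\times t,\\
\widehat\Phi(a,b)&=\int\Phi(a',b')\psi(\Tr(ab'+a'b))\,da'\,db'.
\end{align*}
By \cite[Sections 1, 3, 5 and 6]{jl}, $W_\Phi$ is the restriction to $\diag(e,1)$ of a Whittaker function of the representation induced from $\chi^{\pm1}\circ\Nm$. The Weyl element $w\in\mathrm{SL}_2$ acts by $\Phi\mapsto\widehat\Phi$.

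\begin{lemma}\label{kirillov}
If $W_\Phi=0$ then $W_{\widehat\Phi}=0$. Moreover, $W_\Phi$ lies in the Kirillov model of $\pi_K$ in each of the following cases.
\begin{itemize}
\item[(i)] The place is good.
\item[(ii)] The place is multiplicative and $W_\Phi\in L^2(K^\times)$. Then $W_{\widehat\Phi}$ has the same norm.
\item[(iii)] $K=\R^d$ and $W_\Phi$ is supported on the positive orthant. Then so is $W_{\widehat\Phi}$.
\end{itemize}
\end{lemma}

\begin{proof}
At a good place the induced representation is irreducible, and its Kirillov model is faithful. At the other places $W_\Phi(e)$ is a constant multiple of $\int\Phi(a,e/a)\,da$, so it extends continuously to $K$. When $K$ is a field, its value at $0$ is the $\mathrm{SL}_2(K)$-invariant functional, whose kernel is $\pi_K$. Restriction to $\diag(e,1)$ is therefore again injective. Taking tensor products gives the first claim.

It also shows that $W_\Phi$ belongs to $\pi_K$ as soon as it vanishes on the non-units of $K$. This holds in (ii) and (iii) by continuity. Finally, the $L^2$-norm on the Kirillov model is invariant, and the functions supported on a half-line form an $\mathrm{SL}_2(\R)$-summand of the discrete series.
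\end{proof}

Now let $K$ be a product of totally real extensions of $F$. By Theorem \ref{lehung} and local-global compatibility, the local base changes form a cuspidal representation of $\GL_2(\A_K)$. Suppose that $\Phi=\otimes\Phi_v\in\cS(\A_K^2)$ and that each $W_{\Phi_v}$ lies in its Kirillov model. Invariance of the corresponding cusp form under $w$ says that
\begin{equation}\label{voronoi}
\sum_{e\in K^\times}W_\Phi(e)=\sum_{e\in K^\times}W_{\widehat\Phi}(e).
\end{equation}

\section{The variety $X_d$}\label{Xsec}

\subsection{Overview}
Let $X_d$ be the variety of quadruples $(P,Q,a,b)$, where $P,Q\in G$ and $a,b$ are row vectors of length $d$. Thus $X_0$ is a point. The group $G^2$ acts on the right by
\[
(P,Q,a,b)\cdot(x,y)=(x^{-1}Py^{-t},\,x^{-1}Qy^{-t},\,ax,\,by).
\]
Put $\omega(x,y)=\chi(\det x/\det y)$. For a Schwartz function $\phi$ on $X_d(k)$ or $X_d(\A)$, define
\begin{align*}
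\cF\phi(P,Q,a,b)&=|\det P|^{-1}\int\phi(P^{-1},Q^{-1},a',b')\psi(ab'^t+a'b^t)\,da'\,db',\\
\phi_{x,y}(P,Q)&=\phi((P,Q,\ee,\ee)\cdot(x,y)).
\end{align*}
The operator $\cF^2$ is translation by $(-1,-1)$.

For $t=(t_1,t_2)\in T^2$ and $h\in\cS(G(k)^2)$, consider the Kloosterman integral
\[
\Kl_t(h)=\int_{N^4}h(n_1t_1n_2^t,\,n_3t_2n_4^t)\,\psi(n_1n_2)^{-1}\psi(n_3n_4)\,dn.
\]
Call a distribution $\fB$ on $G^2$ \emph{equivariant} if it transforms under $N^4$ as $\Kl_t$ does. A global example is the Kuznetsov distribution
\[
\fK(h)=\int_{(N(F)\backslash N(\A))^4}\ \sum_{\gamma_1,\gamma_2\in G(F)}h(n_1\gamma_1n_2^t,\,n_3\gamma_2n_4^t)\,\psi(n_1n_2)^{-1}\psi(n_3n_4)\,dn.
\]
For equivariant $\fB$, the function $\fB(\phi_{x,y})$ is left $N$-invariant in $x$ and in $y$. We put
\[
I(\phi,\fB)=\int_{(N\backslash G)^2}\fB(\phi_{x,y})\,\omega(x,y)\,dx\,dy,\qquad O(t,\phi)=I(\phi,\Kl_t).
\]

Let $\Omega\in C_c^\infty(T(k)^2)$. Write $\fB(\Omega)$ for the value of $\fB$ on any test function on $(NTN^t)^2$ whose Kloosterman integrals are given by $\Omega$. We say that $\phi$ is a \emph{lift} of $\Omega$ if, for every equivariant $\fB$, the integrand of $I(\phi,\fB)$ has compact support and $I(\phi,\fB)=\fB(\Omega)$. In that case $O(t,\phi)=\Omega(t)$.

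\begin{theorem}\label{summation}
Let $\phi=\otimes\phi_v\in\cS(X_d(\A))$. Suppose that $\phi_v$ is a lift at each multiplicative place, and a lift of a function supported on $T_+\times T$ at each real place. Suppose also that $\cF\phi_u$ is a lift at some good place $u$. Then
\[
I(\phi,\fK)=I(\cF\phi,\fK).
\]
\end{theorem}

We first deal with convergence.

\begin{lemma}\label{gauge}
Let $\fB_\alpha$ be a measurable family of equivariant distributions, over $k$ or $\A$. Suppose that for some $A$, and continuously in $h$,
\[
\int|\fB_\alpha(h(x^{-1}\,\cdot\,y^{-t}))|\,d\alpha\ll_h(\|x\|\|y\|)^A.
\]
Then $\fB_\alpha(\phi_{x,y})\omega(x,y)|\det xy|^c$ is absolutely integrable in $(\alpha,x,y)$ for all $c$ beyond a bound independent of $\phi$.
\end{lemma}

\begin{proof}
Write $x=z\kappa$ with $z\in T$ and $\kappa$ in the maximal compact subgroup. Translate $\phi$, in the variable $P$ alone, by the $\kappa$-conjugate of the $i$-th simple root subgroup. This multiplies $\fB_\alpha(\phi_{x,y})$ by a character of frequency $z_i/z_{i+1}$. As $\phi$ is smooth, the integrand vanishes when these ratios are large at a finite place, and decreases rapidly at a real place. The same holds for $z_d$, because $\phi$ is Schwartz in $a$. Now $\|z\|$ is bounded by a fixed power of $|\det z|^{-1}$ times a polynomial in these $d$ quantities. Treating $y$ likewise, we are left with convergent Tate integrals.
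\end{proof}

Replacing $\phi$ by $|\det P|^c\phi$ multiplies $\Kl_t(\phi_{x,y})$ by $|\det t_1|^c|\det xy|^{-c}$. So the lemma shows that $O(t,\phi)$ converges absolutely. In the same way $I(\phi,\fK)$ converges absolutely, even after $\fK$ is expanded over the $N(F)^4$-orbits of $(\gamma_1,\gamma_2)$.

\subsection{Orbital integrals}
Given $\xi=(P,Q,a,b)$, put $A=QP^{-1}$ and $B=Q^tP^{-t}$. Let $M_1$ and $M_2$ be the matrices with rows $aA^i$ and $bB^i$, for $0\leq i<d$. The action multiplies them on the right by $x$ and $y$. The characteristic polynomial $f$ of $A$ is invariant, and so is the symmetric matrix
\[
H(\xi)=M_1PM_2^t=(aA^{i+j}Pb^t)_{i,j}.
\]
Call $\xi$ \emph{regular} if $\det H(\xi)\neq0$. Call it \emph{symmetric} if $P=P^t$, $Q=Q^t$ and $a=b$. Acting by $(M_1^{-1},M_2^{-1})$ takes a regular point to a canonical symmetric one. The regular locus is thus a trivial $G^2$-torsor.

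The function $\delta=\det M_1/\det M_2$ on this locus is characterised by two properties: it equals $1$ at symmetric points, and it transforms by $\det x/\det y$. For regular $\xi$ we put
\[
\Orb(\xi,\phi)=\int_{G^2}\phi(\xi g)\,\chi(\delta(\xi g))\,dg.
\]
Over $k$ this is a continuous function of the orbit. For adelic $\phi$, let
\[
\Theta(\phi)=\sum_\xi\Orb(\xi,\phi),
\]
where $\xi$ runs over the canonical representatives of the regular $G(F)^2$-orbits. This converges absolutely. Indeed, $\xi$ and $g$ are regular functions of $\xi g$ and $(\det H)^{-1}$, and $\det H\in F^\times$ has the same height as its inverse. Hence $\|\xi\|\|g\|$ is bounded by a power of $\|\xi g\|$.

Over $\R$, call $\xi$ \emph{positive} if $H(\xi)$ is positive definite. This condition is open and closed in the regular locus. For a symmetric regular point it says that $P$ is positive definite. It forces $f$ to have $d$ distinct real roots, since $A$ is then diagonalisable over $\R$ and has a cyclic vector.

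The measure $|\det P|\,d^\times P\,d^\times Q\,da\,db$ is invariant, and induces a measure on the regular orbits. We call $\phi\in\cS(X_d(k))$ \emph{admissible} in the following cases:
\begin{itemize}
\item the place is good;
\item the place is multiplicative and $\Orb(\cdot,\phi)$ is square-integrable;
\item the place is real and $\Orb(\cdot,\phi)$ is supported on the positive points.
\end{itemize}
A function $\otimes\phi_v$ is admissible if each $\phi_v$ is.

We use the following construction twice. Let $L\subset G^2$ be reductive. Let $Z=Y\times^LG^2$ be a smooth closed subvariety of $X_d$ such that $Y(k)\times G(k)^2\to Z(k)$ is onto. Integration along the fibres is onto on Schwartz functions \cite[Appendix B]{ag}. So there is a Schwartz function $\phi^\sharp$ satisfying the first formula below, and we define $\phi_Y$ by the second:
\begin{equation}\label{slice}
\phi(\xi g)=\int_L\phi^\sharp(\xi l^{-1},lg)\,dl,\qquad \phi_Y(\xi)=\int_{G^2}\phi^\sharp(\xi,g)\omega(g)\,dg\qquad(\xi\in Y).
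\end{equation}
Then $\phi_Y$ is Schwartz, and $\int_{G^2}\phi(\xi g)\omega(g)\,dg=\int_L\phi_Y(\xi l)\omega(l)\,dl$ for regular $\xi$. In both applications, at almost all places, $\phi_Y$ can be taken to be the characteristic function of the integral points when $\phi$ is.

\subsection{The Fourier transform}

\begin{lemma}\label{fourier}
\begin{itemize}
\item[(i)] If $\Orb(\cdot,\phi)=0$, then $\Orb(\cdot,\cF\phi)=0$.
\item[(ii)] If $\phi$ is admissible, then so is $\cF\phi$. At a multiplicative place their orbital integrals have the same $L^2$-norm.
\item[(iii)] If $\phi=\otimes\phi_v$ is admissible, then $\Theta(\phi)=\Theta(\cF\phi)$.
\end{itemize}
\end{lemma}

\begin{proof}
The involution $\xi^*=(P^{-1},Q^{-1},aP,bP^t)$ is equivariant for $(x,y)\mapsto(y^{-t},x^{-t})$. It preserves regular points and symmetric points, hence also $\delta$ and positivity. It preserves the measure too. We may therefore replace $\cF\phi$ by $\widehat\phi(\xi)=\cF\phi(\xi^*)$. This is the Fourier transform in $(a,b)$, with $P,Q$ fixed, for the quadratic form $aPb^t$ and its self-dual measure.

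Fix $(P,Q)$ with $f$ separable, and put $K=k[A]$. The two spaces of row vectors are free $K$-modules of rank one, through $A$ and $B$. As $AP=PB^t$, we can identify both with $K$ so that $aPb^t=\Tr(ab)$. The stabiliser of $(P,Q)$ is $K^\times$, acting by $(a,b)\mapsto(at,bt^{-1})$. The regular orbits with invariant $f$ are thus indexed by $e=ab\in K^\times$; we call them $\xi_e$. The function $\delta$ is a constant times $\Nm(a/b)$. The point $\xi_e$ is positive exactly when $K=\R^d$ and $e$ is positive.

Apply \eqref{slice} with $Y=K\times K$ and $L=K^\times$. The Fourier transform commutes with $L$. We obtain $\Phi\in\cS(K\times K)$ with
\begin{equation}\label{orbW}
\Orb(\xi_e,\phi)=|\Nm\,e|^{-1/2}W_\Phi(e),\qquad \Orb(\xi_e,\widehat\phi)=|\Nm\,e|^{-1/2}W_{\widehat\Phi}(e).
\end{equation}
Lemma \ref{kirillov} now gives (i), and (ii) at a real place, where $f$ is separable. Continuity gives them on the whole regular locus.

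At a multiplicative place, the measure on orbits is a measure in $f$ times additive Haar measure in $e$. So if $\phi$ is admissible, then $W_\Phi\in L^2(K^\times)$ for almost every $f$, and (ii) follows from Lemma \ref{kirillov}. In fact $W_\Phi\in L^2(K^\times)$ for \emph{every} separable $f$. Indeed, all nearby polynomials arise by moving $A$ slightly inside $K$, and this does not change $\Orb(\xi_e,\phi)$ for any $e$.

For (iii), only separable $f$ for which $F[A]$ is totally real contribute to either side. For each of them, Lemma \ref{kirillov} applies at all places. The two sums over $e$ then agree by \eqref{voronoi}, \eqref{orbW} and the product formula.
\end{proof}

\subsection{From $X_d$ to $X_{d-1}$}
The functions $p=aPb^t$ and $q=aQb^t$ are invariant. For a column vector $z$ of length $d-1$, put $n(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. For $p,q\neq0$, define $\iota_{p,q}\colon X_{d-1}\to X_d$ by
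\[
\iota_{p,q}(P_0,Q_0,a_0,b_0)=\bigl(\diag(P_0^{-1},p),\ n(b_0^t)\,\diag(Q_0^{-1},q)\,n(a_0^t)^t,\ \ee,\ \ee\bigr).
\]
Every point with invariants $p,q$ can be moved into its image. One first makes $a=b=\ee$, and then clears the last row and column of $P$. The remaining freedom is $L=\GL_{d-1}^2$, and $(x',y')\in L$ acts on $X_{d-1}$ as $(y'^{-t},x'^{-t})$ does. So the fibre over $(p,q)$ is $X_{d-1}\times^LG^2$.

Let $A_0=Q_0P_0^{-1}$. At $\iota_{p,q}(\xi_0)$, the span of the vectors $\ee A^i$ is the sum of $k\ee$ and the span of the vectors $a_0A_0^{-i}P_0$. The analogous statement holds for $b$. Hence $\iota_{p,q}(\xi_0)$ is regular if and only if $\xi_0$ is. The map $\iota_{p,q}$ preserves symmetric points, and therefore $\delta$. For the same reason, $\iota_{p,q}(\xi_0)$ is positive if and only if $p>0$ and $\xi_0$ is positive.

We write $t\in T^2$ as $t_1=\diag(t_1',p)$, $t_2=\diag(t_2',q)$, and put $t'=(t_1',t_2')$. For $\phi_0\in\cS(X_{d-1}(k))$, the definition of $\cF$ gives
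\begin{equation}\label{lastcol}
\int\phi_0\bigl((P'^{-1},Q'^{-1},z'^t,z^t)\cdot(y'^{-t},x'^{-t})\bigr)\psi(n(z)n(z'))\,dz\,dz'=|\det P'|\,(\cF\phi_0)_{x',y'}(P',Q').
\end{equation}

\begin{lemma}\label{reduce}
Let $\phi\in\cS(X_d(k))$ and $p,q\in k^\times$. Let $\phi^{p,q}\in\cS(X_{d-1}(k))$ be given by \eqref{slice}. Then
\begin{itemize}
\item[(i)] $\Orb(\iota_{p,q}(\xi_0),\phi)=\Orb(\xi_0,\phi^{p,q})$ for all regular $\xi_0$;
\item[(ii)] $O(t,\phi)=|\det t_1'|\,O(t',\cF\phi^{p,q})$;
\item[(iii)] if $\phi$ is admissible, then so is $\phi^{p,q}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{slice}, as $\iota_{p,q}$ preserves $\delta$.

For (ii), let $N'=N\cap\GL_{d-1}$. In $\Kl_t(\phi_{x,y})$ write
\[
n_1=n(r)n_1',\quad n_2=n(r')n_2',\quad n_3=n(r+z)n_3',\quad n_4=n(r'+z')n_4',\qquad n_i'\in N'.
\]
The character does not involve $r,r'$, and these variables act by replacing $(x,y)$ by $(n(r)^{-1}x,n(r')^{-1}y)$. Put $P'=n_1't_1'n_2'^t$ and $Q'=n_3't_2'n_4'^t$. Then $O(t,\phi)$ equals
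\[
\int_{(N'\backslash G)^2}\int_{N'^4}\int\phi\bigl(\iota_{p,q}(P'^{-1},Q'^{-1},z'^t,z^t)\,g\bigr)\,\psi(n(z)n(z'))\frac{\psi(n_3'n_4')}{\psi(n_1'n_2')}\,dz\,dz'\,dn'\,\omega(g)\,dg.
\]
Insert \eqref{slice}, integrate over $z,z'$ by \eqref{lastcol}, and substitute $g\mapsto l^{-1}g$. The result is
\[
|\det t_1'|\int_{G^2}O\bigl(t',\cF\phi^\sharp(\cdot,g)\bigr)\,\omega(g)\,dg=|\det t_1'|\,O(t',\cF\phi^{p,q}).
\]
The integral on the left converges absolutely in $g$ and the variables $(x',y')$ of $O$ together, by Lemma \ref{gauge}. This justifies the rearrangements.

At a real place, (iii) follows from (i). Consider a multiplicative place. In the coordinates $(p,q,\xi_0)$, the measure on orbits is the product measure times a monomial in $|p|$, $|q|$ and $|\det A|$. The last quantity is bounded above and below on the support of $\phi$. By Fubini, $\Orb(\cdot,\phi^{p,q})$ has finite norm for almost all $(p,q)$. This norm is locally constant in $(p,q)$, because $\phi$ is invariant under scaling $P$ and $Q$ by units near $1$. So it is always finite.
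\end{proof}

\subsection{Test functions}

\begin{lemma}\label{support}
Suppose that $O(\cdot,\phi)$ has compact support in $T(k)^2$. Let $C\subset(k^\times)^2$ be the image of this support under $t\mapsto(p,q)$.
\begin{itemize}
\item[(i)] $\Orb(\xi,\phi)=0$ unless the invariants $(p,q)$ of $\xi$ lie in $C$.
\item[(ii)] The function $\phi$ is admissible, provided that in the real case the support lies in $T_+\times T$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $d$; on $X_0$ we have $O=\Orb$. By Lemma \ref{reduce}(ii), each $\cF\phi^{p,q}$ satisfies the same hypotheses. If $(p,q)\in(k^\times)^2\setminus C$, then $O(\cdot,\cF\phi^{p,q})=0$. Induction and Lemma \ref{fourier}(i) then give $\Orb(\cdot,\phi^{p,q})=0$. This proves (i) where $pq\neq0$, and continuity gives the rest.

By induction and Lemma \ref{fourier}(ii), each $\phi^{p,q}$ is admissible. At a real place we have $p>0$ on $C$, so (ii) follows. At a multiplicative place, the norm of $\Orb(\cdot,\phi^{p,q})$ is finite and locally constant on the compact set $C$, and (ii) follows again.
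\end{proof}

\begin{lemma}\label{lift}
Every function $\Omega(t)=\prod_{i=1}^d\Omega_i(t_{1,i},t_{2,i})$, with $\Omega_i\in C_c^\infty((k^\times)^2)$, has a lift.
\end{lemma}

\begin{proof}
Write $\Omega(t)=\Omega'(t')\Omega_d(p,q)$. By induction there is a $\phi_0$ such that $\cF\phi_0$ is a lift of $|\det t_1'|^{-1}\Omega'$. Choose $\beta\in C_c^\infty(k^{2d-2})$ with integral $1$. On the open set $P_{dd}Q_{dd}\neq0$ of $G^2$, define
\[
h\bigl(n(r)Pn(r')^t,\,n(r)Qn(r')^t\bigr)=\beta(r,r')\Omega_d(p,q)\phi_0(\xi_0),\qquad\text{where }(P,Q,\ee,\ee)=\iota_{p,q}(\xi_0).
\]
This is a Schwartz function on that set, so its extension by zero is Schwartz on $G^2$.

For $a_d\neq0$, let $m(a)$ be the identity matrix with its last row replaced by $a$. Take a smooth function $\eta(a,b)$ with compact support in $a_db_d\neq0$, and define
\[
\phi\bigl((P,Q,\ee,\ee)\cdot(m(a),m(b))\bigr)=\eta(a,b)h(P,Q).
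\]
We compute $\fB(\phi_{x,y})$ for $x=x'm(a)$ and $y=y'm(b)$, with $x',y'\in\GL_{d-1}$. On the open set above, $\fB$ factors through integration over the last columns of $n_1,\ldots,n_4$ against their characters. The integral over $r,r'$ contributes $|\det x'y'|$, and the remaining one is \eqref{lastcol}. Hence
\[
\fB(\phi_{x,y})=\eta(a,b)\,|\det x'y'|\,\fB'\bigl((\cF\phi_0)_{x',y'}\bigr),
\]
where $\fB'$ is an equivariant distribution on $\GL_{d-1}^2$ with $\fB'(|\det t_1'|^{-1}\Omega')=\fB(\Omega)$.

The measure on $N\backslash G$ is $|\det x'|^{-1}dx'$ times a smooth measure in $a$. So the integrand of $I(\phi,\fB)$ has compact support, and $I(\phi,\fB)=c\,\fB(\Omega)$ with $c$ depending only on $\eta$. We choose $\eta$ so that $c=1$.
\end{proof}

\subsection{The proof of Theorem \ref{summation}}
Let $\phi=\otimes\phi_v$ be admissible, and suppose that $O(\cdot,\phi_v)$ has compact support for at least one $v$. We claim that
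\begin{equation}\label{chain}
\Theta(\phi)=\sum_{t\in T(F)^2}O(t,\phi).
\end{equation}
This is trivial for $d=0$. In general, orbits with $pq=0$ do not contribute, by Lemma \ref{support}(i). Lemmas \ref{reduce} and \ref{fourier}(iii) therefore give
\[
\Theta(\phi)=\sum_{p,q\in F^\times}\Theta(\phi^{p,q})=\sum_{p,q\in F^\times}\Theta(\cF\phi^{p,q}).
\]
Each $\cF\phi^{p,q}$ satisfies the same hypotheses in rank $d-1$. So \eqref{chain} follows from induction, Lemma \ref{reduce}(ii) and the product formula.

Now let $\phi$ be as in the theorem. It is admissible by Lemma \ref{support}(ii), and so is $\cF\phi$. Each of the two is a lift at some place, so \eqref{chain} applies to both. Expand $\fK$ over $N(F)^4$-orbits. An orbit outside the open cell contributes zero, by the definition of a lift. The other orbits give the terms $O(t,\cdot)$. Thus
\[
I(\phi,\fK)=\Theta(\phi)=\Theta(\cF\phi)=I(\cF\phi,\fK).\qquad\qed
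\]

\section{The functions $L(s,\pi\times\tau\times\tau')$}\label{Lsec}

Let $\sigma$ and $u$ be as in Theorem \ref{semistable}, and put $d=2n$. Let $S$ consist of $u$, the real places, and the places where $\pi$ or $\sigma$ ramifies. Let $\Pi_v$ be the standard module whose Langlands parameter is that of $\sigma_v$ tensored with $\chi_v\oplus\chi_v^{-1}$. For $v\notin S$ this is the desired local tensor product. By Theorem \ref{converse}, it remains to prove the following.

\begin{theorem}\label{nice}
Let $\tau$ be a unitary cuspidal representation of $\GL_d(\A)$ which is supercuspidal at $u$ and spherical at the real places. Then $L^S(s,\Pi\times\tau)$ is nice.
\end{theorem}

\subsection{The spectral expansion}
The spectral decomposition of $L^2(G(F)\backslash G(\A))$ gives
\[
\fK=\iint\fB_{\rho,\tau'}\,d\rho\,d\tau'.
\]
Here $\rho$ and $\tau'$ run over the isobaric sums of unitary cuspidal representations; the rest of the spectrum has no Whittaker coefficients. The distribution $\fB_{\rho,\tau'}$ is a constant times $\otimes_v(B_{\rho_v}\otimes B_{\tau'_v})$. The constant is non-zero almost everywhere \cite{shahidi}. The expansion satisfies the hypothesis of Lemma \ref{gauge}, by Cauchy--Schwarz and the moderate growth of the automorphic kernel, as in \cite[Lemma 4.4]{arthur}.

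Write $\rho=\tau|\det|^s$, where the central character of $\tau$ is trivial on $\R_{>0}\subset F_\infty^\times$. The cuspidal $\tau$ are then atoms of the measure $d\tau$. We have
\[
\fK(\phi_{x,y})=|\det xy|^c\,\fK\bigl((|\det P|^c\phi)_{x,y}\bigr).
\]
So for all large $c$ and $c'$, Lemma \ref{gauge} gives absolutely convergent expansions
\begin{align*}
I(\phi,\fK)&=\iint\int_{\mathrm{Re}\,s=c}J(s,\tau,\tau')\,ds\,d\tau\,d\tau',\\
I(\cF\phi,\fK)&=\iint\int_{\mathrm{Re}\,s=-c'}\widetilde J(s,\tau,\tau')\,ds\,d\tau\,d\tau'.
\end{align*}
Here $J$ is the term of $(\tau|\det|^s,\tau')$ for $\phi$. Likewise $\widetilde J$ is the term of $(\tau^\vee|\det|^{1-s},\tau'^\vee)$ for $\cF\phi$.

Up to a common constant, $J$ and $\widetilde J$ are Euler products. Suppose that $\phi_v$ is a product of functions of $P$, $Q$, $a$ and $b$. The translated Bessel distributions are Whittaker functions of $\tau_v$ and $\tau'_v$ in each of $x$ and $y$. So the local factor $J_v$ is a Rankin--Selberg integral for $\tau_v\times\tau_v'\chi_v$ in $x$, and one for $\tau_v\times\tau_v'\chi_v^{-1}$ in $y$.

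Inverting $P$ or $Q$ replaces $(x,y)$ by $(y^{-t},x^{-t})$ in the corresponding automorphic kernel. Hence $\widetilde J_v$ is formed from the two dual integrals in \eqref{lfe}. Each sign occurs twice, and $\chi_v(-1)=1$. By linearity and continuity we obtain, for all $\phi_v$,
\begin{equation}\label{localJ}
\widetilde J_v(s)=\gamma_v(s)J_v(s),\qquad\gamma_v(s)=\gamma(s,\tau_v\times\tau_v'\chi_v,\psi_v)\,\gamma(s,\tau_v\times\tau_v'\chi_v^{-1},\psi_v).
\end{equation}

\subsection{Isolating one term}

\begin{lemma}\label{isolate}
Let $\phi$ be as in Theorem \ref{summation}, and let $\tau$ be cuspidal. For almost every $\tau'$, the functions $J(s,\tau,\tau')$ and $\widetilde J(s,\tau,\tau')$ continue to the same entire function, which is bounded in vertical strips.
\end{lemma}

\begin{proof}
Let $\Sigma\supset S$ be a finite set outside which $\phi$ and $\psi$ are unramified. The hypotheses of Theorem \ref{summation} persist if we apply spherical Hecke operators $h,h'$ outside $\Sigma$ to the variables $P,Q$. They also persist if we scale $P$ by an element of $\R_{>0}$.

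Take $h$ supported where $|\det|$ is constant; such operators span the Hecke algebra. Given $R>0$, a suitable scaling then multiplies both $J$ and $\widetilde J$ by $\widehat h(\tau)\widehat h'(\tau')R^s$, where the hats denote eigenvalues. So the finite measure in $(\tau,\tau')$ with density
\[
\int_{\mathrm{Re}\,s=c}J(s,\tau,\tau')R^s\,ds-\int_{\mathrm{Re}\,s=-c'}\widetilde J(s,\tau,\tau')R^s\,ds
\]
annihilates all functions $\widehat h\otimes\widehat h'$. These span an algebra closed under conjugation, and they separate points by \cite{js}. Apply Stone--Weierstrass on the compact space of unitary Satake parameters. It shows that the density vanishes almost everywhere.

Discarding a null set of $\tau'$, we may assume this for all large integers $c,c'$ and all rational $R$. By continuity it holds for all $R>0$. The common value of the two integrals is thus $O(R^{c})$ and $O(R^{-c'})$ for all large $c,c'$. Its Mellin transform is the required entire function.
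\end{proof}

\subsection{The proof of Theorem \ref{nice}}
After shifting $s$, we may assume that $\tau$ is normalised as above. We consider the component of the spectrum consisting of
\[
\tau'=\sigma|\det|^{\lambda_0}\boxplus|\cdot|^{\lambda_1}\boxplus\cdots\boxplus|\cdot|^{\lambda_n},\qquad\lambda\in(i\R)^{n+1}.
\]
For such $\tau'$ put
\begin{equation}\label{factor}
\mathcal L(s)=L^S(s,\pi\times\tau\times\tau')=L^S(s+\lambda_0,\Pi\times\tau)\prod_{j=1}^nL^S(s+\lambda_j,\pi\times\tau).
\end{equation}
The function $L^S(s,\pi\times\tau)$ is nice, because $\tau_u$ is supercuspidal and $\pi_u$ is not.

At real places we use fixed lifts of functions as in Lemma \ref{lift}, with the $\Omega_i$ in a countable dense subset of $C_c^\infty(\R_{>0}\times\R^\times)$. At finite places the test functions form a space of countable dimension. So there is a set $\Lambda$ of full measure such that, for $\lambda\in\Lambda$, Lemma \ref{isolate} holds for all the resulting $\phi$ and the global constant is non-zero.

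Fix $\lambda\in\Lambda$ and $s_0\in\mathbb C$. We choose $\phi$ as follows.
\begin{itemize}
\item For $v\notin S$, we make $J_v$ equal to the Euler factor of $\mathcal L$. This is possible because the Hecke algebra realises every smooth operator of finite rank on $\tau_v$ and $\tau'_v$, and the $L$-factors are finite sums of zeta integrals. At almost all places the characteristic function of $X_d(\cO_v)$ does this.
\item For $v\in S\setminus\{u\}$, we take a lift of some $\Omega_v$, supported on $T_+\times T$ if $v$ is real. Then
\[
J_v(s)=(B_{\tau_v}\otimes B_{\tau_v'})(|\det t_1|^s\Omega_v)
\]
is entire of exponential type. The functions of Lemma \ref{lift} span a dense subspace, so by Lemma \ref{bessel} we can arrange $J_v(s_0)\neq0$.
\item At $u$ we make $\cF\phi_u$ a lift, with $\widetilde J_u(s_0)\neq0$. Since $\tau_u$ is supercuspidal and $\tau'_u$ is unramified, $\gamma_u(s)$ is a monomial in $q_u^{-s}$, where $q_u$ is the norm of $u$. By \eqref{localJ}, $J_u$ is also entire of exponential type and non-zero at $s_0$.
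\end{itemize}

Put $D=\prod_{v\in S}J_v$. By Lemma \ref{isolate}, $D\mathcal L$ is entire and bounded in vertical strips. By \eqref{localJ}, the equality $J=\widetilde J$ is the functional equation \eqref{gfe} for $\mathcal L$. Using the Dirichlet series in a right half-plane and the functional equation in a left half-plane, we see that $D\mathcal L$ has finite order. As $D(s_0)\neq0$ and $s_0$ was arbitrary, $\mathcal L$ is entire. An entire quotient of entire functions of finite order has finite order, so $\mathcal L$ is nice.

Now divide in \eqref{factor}. We find that $L^S(s,\Pi\times\tau)$ is a quotient of entire functions of finite order. It satisfies \eqref{gfe}, by multiplicativity of $\gamma$-factors. Given $s_1\in\mathbb C$, we can choose $\lambda\in\Lambda$ with $L^S(s_1-\lambda_0+\lambda_j,\pi\times\tau)\neq0$ for $j=1,\ldots,n$. So there is no pole at $s_1$, and $L^S(s,\Pi\times\tau)$ is nice.\qed

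\medskip
Theorems \ref{converse} and \ref{nice} together give Theorem \ref{semistable}, and hence Theorems \ref{tensor} and \ref{main}.

\section{Further study}

\subsection{Ramified places}
We have identified $\pi_E\boxtimes\sigma$ only at the finite places where both factors are unramified. We have not shown that its other components are those predicted by the local Langlands correspondence.

\subsection{Fields with complex places}
The statement one would most like is that every elliptic curve over every number field is modular, and we do not prove it. Our argument starts from modularity over every totally real extension of the base field. The positivity condition at the real places ensures that no other fields, and no inseparable polynomials, occur in $\Theta(\phi)$. There is no such condition at a complex place. Already over an imaginary quadratic field, the summation formula would require modularity over extensions which are not CM.

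\end{document}
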